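# Smooth compactifications of spaces of stability conditions: a general criterion and the case of quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a projectivized space of Bridgeland stability conditions modulo autoequivalences is a quasi-projective orbifold whenever it satisfies the analogue of Mahler's compactness criterion. It then has a smooth projective compactification. The proof applies to arbitrary triangulated categories and uses no geometric model.

We verify the criterion for the CY₃ categories of all mutation-finite quivers other than the wild Kronecker quivers, including the eleven exceptional classes. For closed surfaces and for $X_7$ we first delete finitely many hypersurfaces. For every other connected quiver we show that no compactification of moderate growth exists.

## 1. Introduction

Let $\mathrm{Stab}^\circ(\mathcal D)$ be a component, of dimension $n\ge2$, of the space of stability conditions on a triangulated category [Br]. Let $\Gamma$ be a group of autoequivalences that preserves it and contains the shift. Barbieri, Möller and So [BMS] set the goal of finding a smooth orbifold compactification of
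$$X=\mathbb C\backslash \mathrm{Stab}^\circ(\mathcal D)/\Gamma .$$
They reach it for the CY₃ category of the $A_n$-quiver, and explain why their boundary is too small already for the Kronecker quiver. In the cases known to us where $X$ is algebraic, this is proved by identifying $X$ with a previously known space, such as a stratum of quadratic differentials [BS]. Our goal is to construct the algebraic structure from the category itself, and to determine for which quivers a compactification exists.

We are guided by the reduction theory of lattices. For a stability condition $\sigma$, let $\lambda_j(\sigma)$ be the least $\rho$ such that the stable objects of mass at most $\rho$ span a lattice of rank at least $j$. The first of these *successive minima* is the systole studied in [Fan]. We say that $X$ has the *Mahler property* if
$$\kappa=\lambda_n/\lambda_1\colon X\to[1,\infty)$$
is proper. This means that a sequence can diverge only by developing several scales of mass. We call a compactification *moderate* if the systole decays at most polynomially at its boundary, see Definition 2.2. Multi-scale compactifications are of this kind, since the systole is comparable to a monomial in the plumbing parameters.

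**Theorem 1.1.** *If $X$ has the Mahler property, then it is canonically a smooth quasi-projective orbifold. It is the complement of a normal crossing divisor in a smooth projective orbifold, and this compactification is moderate.*

Now let $\mathcal D$ be the CY₃ category of a quiver with potential $(Q,W)$. Take the component containing the standard heart and the full group $\Gamma=\mathrm{Aut}^\circ(\mathcal D)$. Write $K_m$ for the Kronecker quiver with $m$ arrows.

**Theorem 1.2.** *Let $Q$ be a connected quiver without loops or 2-cycles, with at least two vertices.*

*(i) Suppose that $Q$ is mutation-finite and is not $K_m$ with $m\geq3$. Let $W$ be its standard potential (Section 2.3). If $Q$ neither comes from a closed surface nor is of type $X_7$, then $X$ has the Mahler property, so the conclusion of Theorem 1.1 holds. In these two remaining cases the conclusion holds for the complement of the hypersurfaces $Z(m)=0$, where $m$ runs through a finite set of classes in the kernel of the Euler form.*

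*(ii) Suppose that $Q$ is mutation-infinite or is $K_m$ with $m\ge3$. Then $X$ has no moderate compactification, for any non-degenerate potential.*

Part (i) includes the Dynkin, affine and elliptic quivers of type $E$, as well as $X_6$ and $X_7$. None of these comes from a surface, and the last two have wild Jacobian algebras [GLS].

### 1.1. Techniques

As in Baily–Borel [BB], the algebraic structure is defined by modular forms. These are invariant holomorphic functions of degree $-k$ in the central charge that are $O(\lambda_1^{-k})$. The functions $-\log(\lambda_1\cdots\lambda_j)$ are plurisubharmonic, so $L^2$-methods produce many such forms. The passage from forms to algebraic charts follows ideas of Demailly [De1] and Mok–Zhong [MZ].

Their theorems assume curvature bounds and topological finiteness, and neither is available here. We use instead the *leaves* along which the short objects keep their central charges. Descent along leaves, modelled on Ash's well-rounded retraction [Ash], and a maximum principle give a polynomial bound for the support constant. The same ideas give a uniform lower bound for the degrees of subvarieties, which replaces topological finiteness. Degenerations never have to be classified, so horizontal ones need no separate treatment.

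For quivers, we rotate a stability condition with bounded $\kappa$ until all simples of its heart have imaginary part bounded below. For surfaces this is a non-divergence statement in the spirit of [MW]. The main categorical input is that every proper subquiver carries an object of bounded length in all the relevant hearts. It plays the role of the boundary curve of a subsurface.

### 1.2. Obstructions and limitations

By Theorem 1.2(ii), no refinement of multi-scale stability conditions can give a moderate compactification for mutation-infinite quivers. We do not exclude compactifications without a growth condition. On the positive side, our boundary is obtained by resolution of singularities, and we give no modular description of its points.

For closed surfaces covered by [BS], the whole of $X$ is already known to be algebraic. For once-punctured closed surfaces and for $X_7$ we leave open whether the deleted hypersurface can be put back.

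### 1.3. Comparison with earlier work

The Thurston compactification [BDL], lax stability conditions [BPPW] and augmented stability conditions [HR] enlarge the stability space before dividing by autoequivalences. They do not aim at an algebraic structure. For surfaces, compactifications come from [BS] and the geometry of strata [BCGGM]. Our proof uses neither identification.

The dichotomy in Theorem 1.2 parallels the classification of complete $\mathcal N=2$ theories by Cecotti–Vafa [CV]. One step in the proof is the density of $g$-vector fans. This is due to Plamondon–Yurikusa [PY] and the work cited there outside types $X_6$ and $X_7$, which are treated in the recent preprint [Pre]. We quote [PY] for the elliptic types and include a short proof for the others.

## 2. Background and notation

This section fixes conventions and collects the results that we quote. For pluripotential theory we refer to [De2].

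### 2.1. Notation and standing assumptions

Central charges factor through a surjection $K(\mathcal D)\to\Lambda\cong\mathbb Z^n$ and satisfy the support property. Put $d=n-1$. We assume that $\Gamma$ acts on $\Lambda$, and we divide it by the subgroup acting trivially on $\mathrm{Stab}^\circ(\mathcal D)$. The letters $c,C$ denote positive constants independent of $\sigma$, which may change from line to line.

We prove Theorem 1.1 in slightly greater generality. Fix a finite $\Gamma$-invariant set $\mathsf M\subset\Lambda\setminus0$, usually empty, and put
$$S=\{\sigma\in\mathrm{Stab}^\circ(\mathcal D): Z(m)\neq0\text{ for }m\in\mathsf M\},\qquad X=\mathbb C\backslash S/\Gamma .$$
A class $\gamma$ is *active* at $\sigma$ if it lies in $\mathsf M$ or is the class of a stable object. Its *length* is $|Z(\gamma)|$. Successive minima and the Mahler property now refer to active classes. For $U\in\mathrm{Hom}(\Lambda,\mathbb C)$ put $\|U\|_\sigma=\sup|U(\gamma)|/|Z(\gamma)|$, the supremum being over active classes.

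We use two standard facts, see [Br, §§6–8] and [BS, §7]. The mass estimate also uses subadditivity of mass [Ik].

* **(S1)** For a given object, stability is an open and semistability a closed condition. Locally on $S$, only finitely many active classes have length below a given bound.
* **(S2)** There is an absolute $\varepsilon_0>0$ such that $\{Z+U:\|U\|_\sigma<\varepsilon_0\}$ lifts to a neighborhood of $\sigma$. On it the logarithm of the mass of any object changes by at most $C\|U\|_\sigma$.

In particular the $\lambda_j$ are continuous. A *minimal basis* at $\sigma$ consists of independent active classes $\gamma_1,\dots,\gamma_n$ of lengths $\lambda_1,\dots,\lambda_n$. The functions $z_j=Z(\gamma_j)$ are local coordinates. Any $r$ independent active classes $\xi_j$, ordered by length, satisfy
$$|Z(\xi_j)|\ge\lambda_j\qquad(j\le r).\tag{2.1}$$

Autoequivalences preserve minimal bases. An autoequivalence that fixes a point and acts trivially on $\Lambda$ is trivial. By (S1), $\Gamma$ therefore acts properly discontinuously.

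Let $\Gamma_3$ be the kernel of the action on $\Lambda/3\Lambda$. A finite-order matrix congruent to $1$ modulo $3$ is trivial. Hence $X_3=\mathbb C\backslash S/\Gamma_3$ is a manifold, and $S/\Gamma_3$ is a principal $\mathbb C^*$-bundle over it. We let $t\in\mathbb C^*$ act by multiplying $Z$ by $t$. The orbifold $X$ is a finite quotient of $X_3$.

### 2.2. The tautological bundle and its metrics

Let $L$ be the line bundle on $X_3$ such that sections of $L^k$ are functions with $s(t\sigma)=t^{-k}s(\sigma)$. Contracting the volume form $dZ$ of $\mathrm{Hom}(\Lambda,\mathbb C)$ with the Euler field gives $K_{X_3}\cong L^n$.

A *metric* on $L$ is an invariant function with $\psi(t\sigma)=\psi(\sigma)-\log|t|$. Its curvature $dd^c\psi$ lives on $X_3$. We use the metrics
$$a=-\log\lambda_1,\qquad b=-\frac1n\sum_{j=1}^n\log\lambda_j,\qquad \alpha_r=\frac12\log\sum_{j\le r}\lambda_j^{-2}.$$
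Then $\alpha_r-a$ is bounded, and $u=a-b$ satisfies $\frac1n\log\kappa\le u\le\log\kappa$.

**Lemma 2.1.** *These metrics are continuous and plurisubharmonic (psh), and $\alpha_n$ is strictly psh on $X_3$.*

*Proof.* A minimal basis at $\sigma$ remains active nearby. By (2.1), replacing each $\lambda_j$ by $|z_j|$ gives a local psh minorant with equality at $\sigma$. This implies the sub-mean value inequality. The minorants of $\alpha_n$ come locally from a finite list. Each is the pullback of the Fubini–Study potential under the local biholomorphism $[z_1^{-1}:\dots:z_n^{-1}]$. ∎

**Definition 2.2.** A *moderate compactification* of $X_3$ is a compact complex manifold containing $X_3$ as the complement of an analytic subset, to which some $L^k$ with $k>0$ extends so that the metric $ka$ is locally bounded above. A compactification of $X$ is *moderate* if it induces such a compactification of $X_3$ after normalization and resolution.

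### 2.3. Quivers with potential and their hearts

We work over $\mathbb C$. Let $(Q,W)$ be non-degenerate, and let $\mathcal D$ be the perfectly valued derived category of its Ginzburg algebra. A heart is *reachable* if it arises from the standard heart by simple tilts and shifts. Simple tilts correspond to mutations [KY].

Except in Section 6, the Jacobian algebra is finite dimensional. A silting object $\bigoplus P_i$ of the perfect derived category then defines a heart $\mathcal H\simeq\mathrm{mod}\,J_{\mathcal H}$, where $J_{\mathcal H}$ is its finite-dimensional endomorphism algebra [Am, BY]. Reachable hearts are of this form. Mutating the silting object at a set of vertices tilts $\mathcal H$ at the corresponding Serre subcategory.

The linear forms $g_i=\chi(P_i,-)$ are dual to the simples $S_i$. We call them the *generators* of $\mathcal H$. The *chamber* of $\mathcal H$ consists of the real linear forms $p=\sum y_ig_i$ with all $y_i>0$. We call $y_i=p(S_i)$ the *width* of $g_i$, by analogy with horizontal strips.

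For a set of vertices $I$, the simples $S_i$ with $i\in I$ generate a thick subcategory $\mathcal V$. It is the common kernel of the functors $\mathrm{Hom}^\bullet(P_j,-)$ with $j\notin I$. It is also the category of the restricted quiver with potential [BMS, §2.4], which is again non-degenerate [GLS, §2].

Call $(Q,W)$ *finite* if it has only finitely many mutations up to relabeling, right-equivalence and scaling of the potential. Then $\Gamma$ has finitely many orbits of reachable hearts [KY]. In particular $\dim J_{\mathcal H}$ is bounded on reachable hearts.

**Standard potentials.** By [FST], a connected mutation-finite quiver other than $K_m$, $m\ge3$, comes from a surface or lies in one of the classes
$$E_{6,7,8},\qquad \widetilde E_{6,7,8},\qquad E^{(1,1)}_{6,7,8},\qquad X_6,\qquad X_7 .$$
On surfaces we take Labardini-Fragoso's potentials with generic scalars [LF, La1, GLS]. In the $E$-types we take the unique non-degenerate potential [GLS, GG]. On $X_7$ we take Ladkani's potential $W_0$ [La2], and on $X_6$ its restriction. By these references the potentials are non-degenerate, Jacobi-finite and finite. They fall into three cases.

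* **(a) Extendable.** Up to mutation, $(Q,W)$ is a proper restriction of a connected finite quiver with potential. For surfaces with boundary, glue a triangle to a boundary segment. The other examples come from $E_l\subset\widetilde E_l\subset E_l^{(1,1)}$ and $X_6\subset X_7$.
* **(b) Tubular.** These are the three classes $E_l^{(1,1)}$.
* **(c) Closed.** These are the closed surfaces and $X_7$. Here there is a class $m\neq0$ in the kernel of the Euler form such that $|g(m)|\le C$ for all generators $g$ of reachable hearts.

For $X_7$ the kernel has rank one, so the bound in (c) follows from finiteness. For a surface, fix a puncture. Rescaling its horocycle grades the cluster algebra [FT], and this grading defines $m$. Up to sign, $g(m)$ is the number of plain ends minus the number of notched ends of the corresponding arc at the puncture.

## 3. The thin part

In Sections 3 and 4 we assume the Mahler property, and we write $\Gamma$ and $X$ for $\Gamma_3$ and $X_3$. The goal of this section is to control the geometry of $S$ polynomially in $\kappa$.

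### 3.1. Leaves and descent

On the open set $\{\lambda_r<\lambda_{r+1}\}$, the span $\Lambda_r$ of the active classes shorter than $\lambda_{r+1}$ is locally constant. The connected components of the fibers of $Z|_{\Lambda_r}$ are called *$r$-leaves*.

**Lemma 3.1.** *Along a path in an $r$-leaf on which $\lambda_{r+1}\ge\rho$, the set of active classes shorter than $\rho$ is constant. In particular $\lambda_1,\dots,\lambda_r$ are constant on $r$-leaves.*

*Proof.* Suppose that a stable object of mass less than $\rho$ becomes strictly semistable. Its stable factors have classes in $\Lambda_r$. At nearby points of the path they remain stable and keep their phases. So the object is strictly semistable there too, a contradiction. ∎

**Lemma 3.2.** *For each $\rho>1$, only finitely many subsets of $\Lambda$, up to $\Gamma$, occur as the set of active classes shorter than $\rho\lambda_1$.*

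*Proof.* Normalize $\lambda_1(\sigma)=1$. By the Mahler property and (S1), it suffices to find a point with the same set of classes, with $\lambda_1=1$ and with $\lambda_n\le2\rho$. We may assume $\lambda_r<\rho\le\lambda_{r+1}$ for some $r<n$. Let $\Omega$ be the path component of $\sigma$ in the intersection of its $r$-leaf with $\{\lambda_{r+1}\ge\rho\}$. We show that $\rho'=\inf_\Omega\lambda_n$ equals $\rho$.

Suppose $\rho'>\rho$. Choose a minimizing sequence $\sigma_k$ with convergent translates $\Phi_k\sigma_k\to\tau$. Let $j\geq r$ be the largest index with $\lambda_j(\tau)<\rho'$. In the coordinates of a minimal basis at $\tau$, shrink $z_{j+1},\dots,z_n$ by a factor running from $1$ to $1-\varepsilon$. For a fixed small $\varepsilon$ this is possible from every point near $\tau$. The path stays in a $j$-leaf and satisfies $\lambda_{j+1}>\rho$. Starting from $\Phi_k\sigma_k$, it therefore stays in $\Phi_k\Omega$. It ends at a point with $\lambda_n\le(1-\varepsilon)\rho'+o(1)$, a contradiction. ∎

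### 3.2. A maximum principle

**Lemma 3.3.** *Let $\psi$ be a psh metric on $L$.*

*(i) On each set $\{u\le c\}$, the function $\psi-a$ attains its maximum at a point with $\lambda_1=\lambda_{n-1}$.*

*(ii) If $\psi-a$ is bounded above, its supremum is attained on the compact set $\{\kappa=1\}$.*

*Proof.* (i) Among the maximizers, take one where $(\lambda_2/\lambda_1,\dots,\lambda_n/\lambda_1)$ is lexicographically least. Suppose that $\lambda_1=\lambda_r<\lambda_{r+1}$ there, with $r\le n-2$. Consider the small holomorphic disc that multiplies $z_{r+1}$ by $e^\zeta$ and $z_n$ by $e^{-\zeta}$. On it $a$ is constant by Lemma 3.1, and $u\le c$ by (2.1). So $\psi$ has an interior maximum on the disc and is constant. For real $\zeta<0$ we obtain a maximizer with smaller $\lambda_{r+1}$, a contradiction.

(ii) The function $(1-\varepsilon)\psi+\varepsilon b-a$ tends to $-\infty$ at infinity, so it has a global maximum. The same argument, varying $z_{r+1}$ alone, puts a maximizer in $\{\kappa=1\}$. Now let $\varepsilon\to0$. ∎

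### 3.3. The support constant

**Proposition 3.4.** *Let $\lambda_1(\sigma)=1$ and let $(\gamma_j)$ be a minimal basis. Then $|\det(\gamma_j)|\le C\kappa^C$, and every active class $\xi=\sum c_j\gamma_j$ satisfies $|c_j|\le C\kappa^C|Z(\xi)|$.*

*Proof.* Taking the supremum over active classes, put
$$\Psi=\sup\Big(\log|\det(\xi_1,\dots,\xi_n)|-\sum_j\log|Z(\xi_j)|\Big).$$
By Cramer's rule it suffices to prove $\Psi\le na+Cu+C$.

The function $\Psi$ is finite by the support property. It is unchanged if we allow arbitrary objects and use their masses, so it is continuous by (S2). If the sum is multiplied by $1+\varepsilon$, the same remarks apply and the supremum is attained. The resulting function is psh as in Lemma 2.1. Letting $\varepsilon\to0$ shows that $\Psi$ is psh.

We claim that
$$\Psi\le C_1\log\lambda_n+C\qquad\text{where }\lambda_1=\lambda_{n-1}=1.\tag{3.1}$$
Lemma 3.3(i), applied to the metric $(\Psi+C_1nb)/(n+C_1n)$, then finishes the proof.

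To prove (3.1) we may assume $\lambda_n(\sigma)>2$. Let $U\in\Lambda^*$ be primitive and vanish on $\Lambda_{n-1}$. The $(n-1)$-leaf of $\sigma$ has a flat coordinate $z$, given by $Z=Z_\sigma+zU$. On its part $\{\lambda_n\ge2\}$, let $D$ be the flat distance to $\{\lambda_n=2\}$. By the Mahler property, $\|U\|$ is uniformly bounded wherever $2\le\lambda_n\le C$. In particular $\|U\|\le1/\rho_0$ where $\lambda_n=2$, with $\rho_0>0$ independent of the leaf.

Let $\xi$ be active at a point of this part of the leaf, with $U(\xi)\ne0$. We show that
$$|Z(\xi)/U(\xi)|\ge D+\rho_0.\tag{3.2}$$
Move $z$ straight towards the zero of $Z(\xi)$. The left side decreases at unit speed. As long as $\xi$ is active we have $\lambda_n\le|Z(\xi)|$, so the path can be continued by (S2).

If the object representing $\xi$ becomes strictly semistable, its stable factors have aligned central charges. One of them has a ratio $|Z/U|$ no larger than that of $\xi$, and its length is smaller by at least $1$. Continue with that factor. After finitely many such changes we reach $\lambda_n=2$, where the ratio is at least $\rho_0$. This proves (3.2).

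Thus $\|U\|\le1/(D+\rho_0)$. Taking $\xi=\gamma_n$ also gives $D(\sigma)\le\lambda_n(\sigma)$. Along an almost shortest path from $\sigma$ to $\{\lambda_n=2\}$, the integral of $\|U\|\,|dz|$ is therefore at most $\log\lambda_n(\sigma)+C$. The function $\Psi$ is bounded at the endpoint by compactness, so (S2) gives (3.1). ∎

**Corollary 3.5.** *If $\lambda_1(\sigma)=1$, then the polydisc of radius $c\kappa^{-C}$ in the coordinates $z_j$ lifts to a neighborhood $\Delta_\sigma$ of $\sigma$. On it, masses change by a factor of at most $2$. The fibers of $\Delta_\sigma\to S/\Gamma$ have at most $C\kappa^C$ points.*

*Proof.* The first two assertions follow from (S2). Suppose that $\Phi\in\Gamma$ maps one point of $\Delta_\sigma$ to another. Then each $\Phi\gamma_j$ lies in $\mathsf M$ or is the class of an object of $\sigma$-mass at most $4\kappa$. Proposition 3.4 bounds its coordinates and their denominators. This leaves at most $C\kappa^C$ possibilities for the action of $\Phi$ on $\Lambda$, and that action determines the image point. ∎

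## 4. The algebraic structure

Let $R_k$ be the space of holomorphic sections of $L^k$ with $|s|\le C\lambda_1^{-k}$. We call $R=\bigoplus R_k$ the ring of *modular forms*. A *cusp form* is one with $|s|\le C\lambda_1^{-k}\kappa^{-1}$. By Lemma 3.3(ii), the norm $\sup|s|\lambda_1^k$ is attained on a fixed compact set. So $R_k$ is finite dimensional by Montel's theorem.

The goal of this section is to identify $X$ with an open subscheme of $\mathrm{Proj}\,R$ of finite type.

### 4.1. Cusp forms

**Proposition 4.1.** *For any finite subset of $X$ and all large $k$, cusp forms of weight $k$ realize arbitrary 1-jets on that subset.*

*Proof.* By Richberg's theorem there are smooth strictly psh metrics $\alpha$ and $\beta$ at bounded distance from $\alpha_n$ and $(\alpha_n+b)/2$. Then $v=\alpha-\beta+C\ge2$ is an exhaustion. Hence
$$dd^c(\alpha-\log v)=(1-v^{-1})\,dd^c\alpha+v^{-1}dd^c\beta+v^{-2}\,dv\wedge d^cv$$
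is a complete Kähler metric.

Apply the $L^2$-estimates [De2, Ch. VIII] to $K_X\otimes L^k=L^{k+n}$. Use the metric $k\beta$, modified by cut-off logarithmic poles at the given points. For large $k$ we obtain sections with the prescribed jets and with $\int_X|s|^2e^{-2k\beta}<\infty$.

Up to a constant, this is the integral against $|dZ|^2$ over $\{1/2\le\lambda_1\le2\}\subset S/\Gamma$. For $\lambda_1(\sigma)=1$, the sub-mean value inequality on $\Delta_\sigma$ gives
$$|s(\sigma)|\le C_s\kappa^Ce^{k\beta(\sigma)}\le C_s'\,\kappa^{C-k/2n}.$$
The exponent $C$ does not depend on $k$, so $s$ is a cusp form for large $k$. ∎

### 4.2. Degrees of subvarieties

For an irreducible closed analytic subset $Y\subset X$ of dimension $e$, put $\deg Y=\int_Y(dd^ca)^e$. Near a point with $\lambda_1=\lambda_r<\lambda_{r+1}$, the function $a+\log|z_1|$ depends on only $r-1<d$ coordinates. Hence $(dd^ca)^d$ is supported on $\{\kappa=1\}$, and $\deg X<\infty$.

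**Lemma 4.2.** *If $\psi_1,\dots,\psi_e$ are continuous psh metrics on $L|_Y$ with $\psi_i\le a+C$, then*
$$\int_Ydd^c\psi_1\wedge\dots\wedge dd^c\psi_e\le\deg Y .$$
*If $t\in R_k$ does not vanish identically on $Y$, the degrees of the components of $Y\cap\{t=0\}$ add up to at most $k\deg Y$.*

*Proof.* Put $\psi'=(1-\varepsilon)\psi_1+\varepsilon b$. The metric $\max(\psi'+A,a)$ equals $a$ outside a compact set. For large $A$ it equals $\psi'+A$ near any given compact set. By Stokes' theorem, and letting $\varepsilon\to0$, replacing $\psi_1$ by $a$ does not decrease the integral. Repeat this for the other factors.

For the second assertion take $\psi_1=\max(\frac1k\log|t|,a-A)$ and $\psi_i=a$ for $i>1$. Let $A\to\infty$ and use the Lelong–Poincaré formula. ∎

**Proposition 4.3.** *There is $c>0$ with $\deg Y\ge c$ for all $Y$.*

*Proof.* We may assume $e>0$. Let $r$ be the largest index such that $\lambda_r\le10^r\lambda_1$ at some point $x\in Y$. If $r<n$, then $\lambda_{r+1}>10^{r+1}\lambda_1$ everywhere on $Y$.

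A *frame* at $\sigma$ is an $r$-tuple of independent active classes whose central charges $z_j$ satisfy
$$\sum_j|z_j|<\sum_{j\le r}\lambda_j+\tfrac12\lambda_1,\qquad \max_j|z_j|<2\cdot10^r\lambda_1.\tag{4.1}$$
Framed stability conditions modulo $\mathbb C\times\Gamma$ form a manifold with a local biholomorphism to $X$. By Lemma 3.2 its fibers have at most $N$ points, with $N$ independent of $Y$.

Put $\zeta=(z_2/z_1,\dots,z_r/z_1)$. Near $Y$, the first $r$ members of a minimal basis are linear combinations of the frame. Their coefficients lie in a fixed finite set, again by Lemma 3.2. So for $j\le r$ the function $\lambda_j/|z_1|$ agrees at each point with one of finitely many functions $|\ell(\zeta)|$, where $\ell$ is affine.

Frame $x$ by a minimal basis and let $\zeta_0$ be the value of $\zeta$. Let $\Omega$ be the connected component of this point in $\{|\zeta-\zeta_0|<2\varepsilon\}$, taken inside the preimage of $Y$. On $\Omega$, the continuous function $\lambda_j/|z_1|$ takes values in boundedly many intervals of length $O(\varepsilon)$. Its oscillation is therefore $O(\varepsilon)$. For a small $\varepsilon$ independent of $Y$, the inequalities (4.1) thus hold on $\Omega$ with a fixed margin.

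It follows that $\Omega\cap\{|\zeta-\zeta_0|\le\varepsilon\}$ is proper over $Y$. Indeed, suppose that a member of a frame ceased to be active in a limit. Passing to suitable stable factors would preserve independence and lower $\sum|z_j|$ by at least $\lambda_1$. This contradicts (2.1) and (4.1).

The set $\Omega\cap\{\zeta=\zeta_0\}$ is discrete. Otherwise, on a component of positive dimension, the strictly psh function $\beta+\log|z_1|$ would tend to $-\infty$ at infinity and so attain a maximum.

Let $\chi(\zeta)$ be a cut-off function equal to $1$ near $\zeta_0$ and supported in the $\varepsilon$-ball. Let $f\le0$ be the sum of $\chi\log|\zeta-\zeta_0|$ over the fibers of $\Omega\to Y$. Near $\Omega$ we have
$$dd^c\alpha_r\ge c\,dd^c|\zeta|^2 ,$$
because the minorants $\frac12\log\sum|\ell_j(\zeta)|^{-2}$ of $\alpha_r+\log|z_1|$ come from a finite list, with $c\le|\ell_j|\le C$. Hence $\psi=\alpha_r+\varepsilon'f$ is psh on $Y$, for some $\varepsilon'>0$ independent of $Y$.

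The poles of $\psi$ are isolated, and $\psi\le\varepsilon'\log\mathrm{dist}(\cdot,x)+O(1)$ near $x$. By comparison of Lelong numbers [De2, Ch. III], $(dd^c\psi)^e\wedge[Y]$ has mass at least $(\varepsilon')^e$ at $x$. Applying Lemma 4.2 to $\max(\psi,a-A)$ and letting $A\to\infty$ gives $\deg Y\ge(\varepsilon')^e$. ∎

**Corollary 4.4.** *Every family of modular forms without common zeros has a finite subfamily without common zeros.*

*Proof.* By Lemma 4.2 and Proposition 4.3, the zero set of finitely many forms has finitely many irreducible components. Finitely many further members of the family therefore lower its dimension. ∎

### 4.3. Affine charts

Given $x\in X$, choose cusp forms $s_0,\dots,s_d$ of equal weight such that $s_0(x)\neq0$ and $w=(s_1/s_0,\dots,s_d/s_0)$ is a local coordinate system at $x$. Let $\mathrm{Jac}$ be the Jacobian determinant of $(s_0,\dots,s_d)$ with respect to $dZ$. It is a section of a power of $L$ and does not vanish at $x$.

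Cauchy's estimates on $\Delta_\sigma$ give $|\mathrm{Jac}|\le C\kappa^C$ where $\lambda_1=1$. So $t=s_0^N\,\mathrm{Jac}$ is a cusp form for large $N$. Let $k$ be its weight, and put
$$X_t=\{t\ne0\},\qquad \varphi=ka-\log|t|\ \ge\ \log\kappa-C .$$
The function $k\alpha-\log|t|$ is a strictly psh exhaustion, so $X_t$ is Stein. The ring $\mathcal O_t=\bigcup_m t^{-m}R_{mk}$ consists exactly of the holomorphic functions on $X_t$ that are $O(e^{C\varphi})$.

**Proposition 4.5.** *The manifold $X_t$ is an affine variety with coordinate ring $\mathcal O_t$.*

*Proof.* The map $w\colon X_t\to\mathbb C^d$ is a Riemann domain. Let $\delta$ be the minimum of $1$ and its boundary distance. By Oka's theorem, $-\log\delta$ is psh.

Where $\lambda_1=1$, the identity $|t|=e^{-\varphi}$ and the upper bounds for $s_0$ and $\mathrm{Jac}$ show that both have absolute value at least $ce^{-C\varphi}$. Cauchy's estimates and the inverse function theorem on a slice of $\Delta_\sigma$ then give
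$$|w|\le Ce^{C\varphi},\qquad\delta\ge ce^{-C\varphi}.\tag{4.2}$$

Consider the Hilbert space of holomorphic functions with
$$\int_{X_t}|h|^2\,\delta\,(1+|w|^2)^{-2d}\,|dw|^2<\infty .$$
By (4.2) and the sub-mean value inequality, it is contained in $t^{-m}R_{mk}$ for a single $m$. So it has a finite orthonormal basis $h_1,\dots,h_l$. Apply the Ohsawa–Takegoshi theorem [OT] successively to the $d$ functions $w_i-w_i(y)$, with weight $-\log\delta$. This gives, for every $y\in X_t$,
$$\sum_i|h_i(y)|^2\ge c\,\delta(y)^{-1}(1+|w(y)|^2)^{-2d}.\tag{4.3}$$

Any map defined by elements $f_i/t^m$ of $\mathcal O_t$ has finite Fubini–Study volume on $X_t$. To see this, apply Lemma 4.2 to the maximum of $a-A$ and $\frac1{2mk}\log(|t|^{2m}+\sum|f_i|^2)$, and let $A\to\infty$. In particular, a family of disjoint $\varepsilon/4$-balls centered in $\{\delta\ge\varepsilon,\ |w|\le1/\varepsilon\}$ has bounded cardinality. So this set is compact.

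By (4.3), $(w,h)\colon X_t\to\mathbb C^{d+l}$ is now a proper immersion. Its image has finite volume and is algebraic by the theorems of Bishop and Chow. By Proposition 4.1 we may add functions from $\mathcal O_t$ to make the map generically injective. Then $X_t$ is the normalization of its image, and hence affine.

Adding any further element of $\mathcal O_t$ gives the same normalization, so that element is regular. Conversely, regular functions are integral over $\mathcal O_t$ and therefore satisfy its growth condition. ∎

### 4.4. The compactification

*Proof of Theorem 1.1.* By Corollary 4.4, finitely many of the charts $X_t$ cover $X$. Propositions 4.1 and 4.5 identify $X$ with the union of the corresponding affine open subsets of $\mathrm{Proj}\,R$. So $X$ is a smooth variety on which a power of $L$ is ample.

This structure involves no choices. The finite group by which we must divide to recover the original orbifold therefore acts algebraically. Take an equivariant projective closure and apply equivariant resolution of singularities. We obtain a smooth projective variety $\overline X$ with normal crossing boundary. Its finite quotient is the required orbifold.

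It remains to prove moderate growth. Let $\pi\colon X_t\to\mathbb C^d$ be a Noether normalization. The fiberwise sum $\pi_*\varphi$ is psh and bounded below. By Lemma 4.2,
$$\int_{\mathbb C^d} dd^c\pi_*\varphi\wedge\omega_{FS}^{d-1}<\infty .$$
Jensen's formula shows that its means over spheres of radius $\rho$ are $O(\log\rho)$. The sub-mean value inequality gives $\varphi\le C\log(2+|\pi|)$.

Extend $L^k$ algebraically to $\overline X$. Then $ka=\varphi+\log|t|$ grows at most logarithmically at general points of the boundary. After twisting the extension by a large multiple of the boundary, $ka$ is bounded above near these points. Psh functions extend across analytic sets of codimension two, so $ka$ is locally bounded above everywhere. ∎

## 5. Compactness for mutation-finite quivers

We return to $\Gamma=\mathrm{Aut}^\circ(\mathcal D)$ and to the cases (a)–(c) of Section 2.3. The goal of this section is to prove the Mahler property. We write $[\mathcal H,\mathcal H[1]]$ for the set of forward tilts of $\mathcal H$. We write $\ell_{\mathcal H}(E)$ for the total length of the cohomology objects of $E$ in $\mathcal H$. This number is subadditive in triangles.

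### 5.1. Boundary objects

Fix a reachable heart $\mathcal H$ and a set of vertices $I$, with associated subcategory $\mathcal V$. Suppose that the functors $\mathrm{Hom}^\bullet(P_j,-)$, $j\notin I$, are concentrated in degree zero on some heart. Its t-structure restricts to $\mathcal V$, and its aisle is
$$\{E:\ \mathrm{Hom}^{>0}(P_j,E)=0\text{ for }j\notin I,\ \ \mathrm{Hom}(E,\mathcal V^{>0})=0\}.$$
Indeed, the first condition puts $\tau^{>0}E$ in $\mathcal V$, and the second then forces it to vanish. So such hearts, and their order, are determined by their restrictions to $\mathcal V$. Performing the same simple tilts in $\mathcal V$ and in $\mathcal D$, we obtain:

* **(L)** The tilt of $\mathcal H$ at a torsion-free class contained in $\mathcal V$ is obtained by simple tilts, provided its restriction to $\mathcal V$ is.

Call such a heart *adapted* if it comes from a silting object and has the $g_j$, $j\notin I$, among its generators. A reachable heart in $[\mathcal H,\mathcal H[1]]$ with these generators is adapted, because the $g_j$ vanish on the torsion-free class. If $\mathcal H'$ is adapted, so are its forward and backward tilts $\mathcal H'^{\pm}$ at $\mathcal H'\cap\mathcal V$.

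**Lemma 5.1.** *Let $(Q,W)$ be connected and finite, and let $I$ be a non-empty proper set of vertices. There is a non-zero $B\in\mathcal H\cap\mathcal V$ with $\ell_{\mathcal H'}(B)\le C$ for all reachable adapted $\mathcal H'\in[\mathcal H,\mathcal H[1]]$. The constant depends only on $\mathcal D$.*

*Proof.* Let $\mathcal H_1\le\mathcal H_2\le\mathcal H_1[1]$ be adapted, with torsion pair $(\mathcal T,\mathcal F)$ in $\mathcal H_1$. Let $S^1,S^2$ be their simples at a vertex $j\notin I$. Since $\mathcal F\subset\mathcal V$, both lie in $\mathcal T$.

The object $S^2$ has no non-zero map to $\mathcal F$. Being simple in $\mathcal H_2$, it has none to $\mathcal T\cap\mathcal V$ either. So its top in $\mathcal H_1$ is $S^1$, and it is a quotient of an indecomposable projective. Dually, $S^1$ has socle $S^2$ in $\mathcal H_2$. Therefore
$$\ell_{\mathcal H_1}(S^2)\le\dim J_{\mathcal H_1},\qquad \ell_{\mathcal H_2}(S^1)\le\dim J_{\mathcal H_2}.\tag{5.1}$$

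Choose $j\notin I$ adjacent to $I$, and let $S^-,S^0,S^+$ be the simples at $j$ in $\mathcal H^-,\mathcal H,\mathcal H^+$. The objects $\ker(S^+\to S^0)$ and $S^-/S^0$ lie in $\mathcal H\cap\mathcal V$. If both vanished, $S^0$ would have no extensions with $\mathcal H\cap\mathcal V$ in either direction. Let $B$ be one of them that is non-zero.

Since $\mathcal H\le\mathcal H'\le\mathcal H^+$, the inequalities (5.1) bound $\ell_{\mathcal H'}(S^0)$ and $\ell_{\mathcal H'}(S^+)$. Since $\mathcal H^-\le\mathcal H'^-\le\mathcal H$, they bound the length of $S^-$ in $\mathcal H'^-$. They also bound the lengths in $\mathcal H'$ of the simples of $\mathcal H'^-$. Only finitely many pairs $(\mathcal H',I)$ occur up to autoequivalence, so all these bounds are uniform. ∎

In case (a) we may apply the lemma in the larger category. It then also gives a non-zero $B\in\mathcal H$ of bounded length in every heart of $[\mathcal H,\mathcal H[1]]$ that is obtained from $\mathcal H$ by simple tilts.

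### 5.2. Density of chambers

Call a real linear form $p$ *generic* if it is injective on $\Lambda$. There is then a unique heart $\mathcal H_p\in[\mathcal H,\mathcal H[1]]$ on which $p$ is positive. Its torsion class consists of the objects all of whose non-zero quotients have $p>0$.

**Proposition 5.2.** *For every reachable $\mathcal H$, the chambers of the reachable hearts in $[\mathcal H,\mathcal H[1]]$ have dense union. In case (a), every $\mathcal H_p$ is obtained from $\mathcal H$ by simple tilts. In case (c), every $\mathcal H_p$ is reachable.*

*Proof.* Case (b) is [PY, Theorem 5.17]. For the other cases we use induction on $n$, allowing disconnected quivers in (a). Proper subquivers belong to case (a). Let $G$ be the open set of forms near which the assertion holds for all generic forms. It contains the chamber of $\mathcal H$.

In case (c) put $f(p)=|p(m)|$. In case (a) take $B$ as above and put
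$$f(p)=\max_{N\subset B}\big(p(N)-p(B/N)\big)\ \ge\ |p(B)|.$$
The maximum is attained at the torsion part of $B$. In both cases, if the assertion holds for $p$, then some generator of $\mathcal H_p$ has width at least $cf(p)$.

The set $G$ meets every component of $\{f>0\}$. In case (c), use $\mathcal H$ and $\mathcal H[1]$. In case (a), the set $\{f>0\}$ is connected unless $f$ vanishes on the whole hyperplane $p(B)=0$. Then $[B]$ is proportional to the class of a simple subobject, and the tilt at this simple gives a chamber on the other side.

We claim that $p\in G$ whenever $f(p)>0$ and $p+\varepsilon e\in G$ for all small $\varepsilon>0$, where $e$ is positive on $\mathcal H$. The dual argument gives the same statement for $p-\varepsilon e$. Any two points in a component of $\{f>0\}$ are joined by a polygon whose sides have such directions $\pm e$. So the claim proves the proposition.

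Choose generic $p_k\in G$ decreasing to $p$ on each simple of $\mathcal H$. The hearts $\mathcal H_k=\mathcal H_{p_k}$ increase, and each has a generator of width at least some $c'>0$. Every simple of $\mathcal H$ lies in $\mathcal H_k$ up to shift, so these generators take bounded values on the simples of $\mathcal H$. After passing to a subsequence, they all equal one form $g$.

Let $\mathcal N$ be the set of objects $N\in\mathcal H_1$ with $g(N)=1$ and with no non-zero quotient in $\ker g$. They are quotients of a single projective, so they have finitely many classes. The heart $\mathcal H_k$ is a tilt of $\mathcal H_1$ at a class inside $\ker g$. Hence $\mathcal N\subset\mathcal H_k$ and $p_k\ge c'$ on $\mathcal N$. Every generic $p'$ near $p$ is therefore positive on $\mathcal N$.

Tilt $\mathcal H_1$ at the torsion-free class that $p'$ defines in $\mathcal H_1\cap\ker g$. By induction and (L), the result is obtained by simple tilts. The form $p'$ is positive on its simples in $\ker g$. The remaining simple belongs to $\mathcal N$, as in the proof of Lemma 5.1. So $p'$ is positive on this heart. Since $\mathcal H_{p'}$ also lies in $[\mathcal H_1,\mathcal H_1[1]]$, the two hearts agree. Thus $p\in G$. ∎

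For $\sigma=(\mathcal P,Z)$ put $p_\theta=\mathrm{Im}(e^{-i\pi\theta}Z)$ and $\mathcal H^\theta=\mathcal P(\theta,\theta+1]$. Call the direction $\theta$ *good* if $\mathcal H^\theta$ is reachable and $p_\theta$ lies in its chamber.

**Corollary 5.3.** *The stability conditions with a dense set of good directions are dense in $\mathrm{Stab}^\circ(\mathcal D)$.*

*Proof.* The set where $0$ is good is open and non-empty. Consider a chart that is a product of convex sets in $\mathrm{Re}\,Z$ and $\mathrm{Im}\,Z$ and that meets this set. Starting from such a point and varying $\mathrm{Re}\,Z$ preserves $\mathcal H^0$. By Proposition 5.2, the direction $1/2$ is good for a dense set of values of $\mathrm{Re}\,Z$. For each of them, the same argument makes the direction $1$, and hence $0$, good for a dense set of values of $\mathrm{Im}\,Z$.

So the closure of our set is open, and the set is dense. Now apply Baire's theorem to all rational directions. ∎

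It follows that $\Gamma$ preserves the set of reachable hearts. In case (c) the orbit $\mathsf M=\Gamma m$ therefore has bounded coordinates and is finite. In the other cases put $\mathsf M=\emptyset$.

### 5.3. Wide strips

From now on let $\lambda_1(\sigma)=1$ and $\lambda_n(\sigma)\le K$, and suppose that the good directions of $\sigma$ are dense. Constants may depend on $K$. Call $\sigma$ *$\eta$-wide* if there is an interval of length $\eta$ in which every good direction has a generator of width at least $\eta$.

**Proposition 5.4.** *The $\eta$-wide stability conditions as above lie in a compact subset of $S/\Gamma$.*

*Proof.* For $r=0,\dots,n$ we construct an interval $\Theta_r$ of length $c_r$ and forms $g_1,\dots,g_r$ with the following property. For every good $\theta\in\Theta_r$, these forms are distinct generators of $\mathcal H^\theta$ of width at least $c_r$. If $r<n$, there is moreover a further generator of width at least $c_r$. The case $r=0$ is the hypothesis, and we may assume $c_0<1$.

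Let $g$ be a generator of width at least $c_r$. Every stable object $E$ lies in $\mathcal H^\theta$ up to shift, so $c_r|g(E)|\le|Z(E)|$. Also $g$ is bounded on $\mathsf M$. Hence $g$ takes bounded integer values on a minimal basis, and only boundedly many such $g$ occur. By the pigeonhole principle, the same further generator $g_{r+1}$ occurs at two good directions $\theta_1<\theta_2$ of $\Theta_r$ with $\theta_2-\theta_1\ge c$.

The form $g_{r+1}$ is non-negative on both hearts, so it vanishes on $\mathcal P(\theta_1,\theta_2]$. Let $\theta\in[\theta_1,\theta_2]$ be good. Then $g_{r+1}$ is non-negative on $\mathcal H^\theta$. It vanishes on a Serre subcategory of rank $n-1$, which contains shifts of the other simples of $\mathcal H^{\theta_1}$. Being primitive, it is a generator of $\mathcal H^\theta$. The corresponding simple has phase in $(\theta_2,\theta_1+1]$, so $p_{\theta_1}$ and $p_{\theta_2}$ are at least $c_r$ on it. By concavity of the sine, the same holds for $p_\theta$.

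If $r+1<n$, apply Lemma 5.1 to $\mathcal H^{\theta_1}$ and the set $I$ of remaining vertices. Let $E$ be a stable factor of $B$. For good $\theta\in[\theta_1,\theta_2]$, a shift of $E$ is a subquotient of a cohomology object of $B$ in $\mathcal H^\theta$. Hence
$$|p_\theta(E)|\le C\max_{i\in I}y_i(\theta).\tag{5.2}$$
Since $|Z(E)|\ge1$, the left side is at least $c$ on a subinterval of length $c$. This completes the induction.

We obtain a good direction in which all widths are at least $c_n$. A minimal basis then has bounded integer coordinates in the basis of simples. By Cramer's rule the $|Z(S_i)|$ are bounded. So a rotation of $\sigma$ lies in a compact subset of the open cell of a reachable heart, with $|Z|\geq1$ on $\mathsf M$. There are finitely many such hearts modulo $\Gamma$. ∎

In case (a), every $\sigma$ under consideration is $\eta$-wide for a uniform $\eta$. This follows from (5.2), with $B$ supplied by the larger category and $I$ the set of all vertices. In case (c) it follows from $|p_\theta(m)|\le C\max y_i$ and $|Z(m)|\ge1$.

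### 5.4. The tubular quivers

In case (b) all widths can be small, and we first have to deform $\sigma$. Let $\mathbb X$ be the corresponding tubular weighted projective line. We use the following facts [LM, BKL, Am, GG].

* **(T1)** The form $q(x)=\langle x,x\rangle$ on $K(\mathbb X)$ is positive semi-definite. Its radical $\mathrm{Rad}$ has rank two, and the Euler form is skew and non-degenerate on it. Write $\bar x$ for the projection to $\mathrm{Rad}_{\mathbb Q}$ along $\mathrm{Rad}^\perp$. Indecomposables of $D^b(\mathbb X)$ satisfy $q\le1$, so $[E]-\bar E$ is bounded.
* **(T2)** An indecomposable $E$ has $\bar E\ne0$ and a phase $\psi(E)\in\mathbb R$ lifting the direction of $\bar E$. The phase is invariant under the Auslander–Reiten translation $\tau$. If $\mathrm{Hom}(E,F)\ne0$, then $\psi(E)\le\psi(F)\le\psi(E)+1$. Strict inequalities between these phases imply $\langle\bar E,\bar F\rangle>0$. Cutting at any rational direction gives a heart equivalent to $\mathrm{coh}\,\mathbb X$. Each primitive $r\in\mathrm{Rad}$ is the class of an object $M_r\cong\tau M_r$ in a homogeneous tube.
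* **(T3)** The cluster category is $\mathcal C=D^b(\mathbb X)/\tau^{-1}[1]$. The silting object of a reachable heart maps to a tilting sheaf $T$, for any choice of cut. The algebra $A=\mathrm{End}_{\mathbb X}(T)$ has global dimension at most two. The algebra $J=\mathrm{End}_{\mathcal C}(T)$ is the tensor algebra of the $A$-bimodule $\mathrm{Ext}^2_A(DA,A)$.

**Proposition 5.5.** *There is $\eta>0$ with the following property. Every $\sigma$ as in Section 5.3 is $\eta$-wide, or has an $\eta$-wide deformation $\sigma'$, with dense good directions, such that $\|Z'-Z\|_\sigma$ is smaller than a prescribed constant.*

*Proof.* Let $\eta$ be small and suppose that $\sigma$ is not $\eta$-wide. After a rotation there are good directions $0$ and $\theta'\in[0.4,0.6]$ whose widths $y_i$ and $y_j'$ are all less than $\eta$. Let $T,T'$ be the corresponding objects of $\mathcal C$, and put $p=p_0$ and $p'=p_{\theta'}$.

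*Step 1: a norm on the radical.* Define $\nu=\nu_T+\nu_{T'}$ on $\mathrm{Rad}_{\mathbb R}$ by
$$\nu_T(r)=\sum y_i|\langle T_i,r\rangle|,\qquad \nu_{T'}(r)=\sum y'_j|\langle T'_j,r\rangle| .$$
For primitive $r$, the module $M=\mathrm{Hom}_{\mathcal C}(T,M_r)\in\mathcal H^0$ is non-zero and satisfies $p(M)=\nu_T(r)$. The sum of $|p'|$ over its Harder–Narasimhan factors is $\sum_j y_j'\dim\mathrm{Hom}^\bullet(P_j',M)$.

A two-term presentation of $P'_j$ gives a triangle $T^1\to T^0\to T_j'$ in $\mathcal C$ with $T^0,T^1\in\mathrm{add}\,T$. Since $M_r[1]\cong M_r$ in $\mathcal C$, it follows that $\dim\mathrm{Hom}^\bullet(P'_j,M)\le2|\langle T_j',r\rangle|$. So the mass of $M$ is at most $C\nu(r)$. This mass is at least $1$. Hence $\nu$ is a norm, and $\nu(\bar E)\ge c$ for every indecomposable $E$.

*Step 2: the central charge.* The numbers $\langle\bar T_i,\bar T_l\rangle$ are bounded, because $\dim J$ is. Thus $\nu_T(\bar T_i)=O(\eta)$, and likewise $\nu_{T'}(\bar T'_j)=O(\eta)$. Let $v,v'$ be $\nu$-unit vectors along $\bar T_1,\bar T_1'$ with $\langle v,v'\rangle>0$. Up to an error $O(\eta)(|x|+|x'|)$, we get
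$$\nu_T(xv+x'v')=|x'|,\qquad\nu_{T'}(xv+x'v')=|x| .$$
So, measured in the basis $(v,v')$, all the $\bar T_i$ are $O(\eta)$-close to the line of $v$, and all the $\bar T_j'$ to the line of $v'$.

Choose lifts to $D^b(\mathbb X)$ with phases near $0$ and $1/2$ respectively, and a cut near $-1/4$. Then $\mathrm{Ext}^1(T,T')=0$, so each $T'_j$ has a two-term resolution by $\mathrm{add}\,T$ in the heart. This resolution computes the generator $g_j'$, since the index of $T'_j$ is well defined [DK]. Under $\Lambda=K(A)=K(\mathbb X)$ we obtain
$$p=\sum y_i\langle T_i,-\rangle,\qquad p'=\sum y_j'\langle T_j',-\rangle .$$
Up to $O(\eta)$, the pair $(p,p')$ takes the values $(0,-1)$ at $v$ and $(1,0)$ at $v'$. So $Z$ maps $\mathrm{Rad}_{\mathbb R}$ isomorphically to $\mathbb C$, preserves orientation, and satisfies $|Z|\ge c\nu$. Normalize the phases by $\pi\psi(E)=\arg Z(\bar E)$, with $\psi(T_i)=O(\eta)$. On bounded subsets of $\mathrm{Rad}^\perp$ we have $Z=O(\eta)$.

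Fix $0\ne\gamma\in\mathrm{Rad}^\perp$. Let $U$ be a real linear form of size $O(\varepsilon)$ that vanishes on $\mathrm{Rad}$ and has $U(\gamma)=\varepsilon$. We choose $\varepsilon$ small and then $\eta\ll\varepsilon$. Let $\sigma'$ have heart $\mathcal H^0$ and central charge $Z+U$, perturbed by an arbitrarily small amount so that its good directions are dense.

*Step 3: the stable objects.* We show that all stable classes of $\sigma$ and of $\sigma'$ satisfy $q\le1$. The argument is a variant of the inducing construction in [IQ].

An indecomposable $A$-module receives a non-zero map from some $T_i$, so its phase $\psi$ lies in $[-C\eta,1+C\eta]$. By Step 2 and (T1), its phase for $\sigma$ or $\sigma'$ is $\psi+O(\varepsilon)$. Let $E$ be a stable $J$-module, and let $N$ be its maximal destabilizing $A$-submodule. Filtering $N$ and $E$ by stable $A$-modules, (T2) gives
$$\mathrm{Hom}_A\big(N\otimes_A\mathrm{Ext}^2_A(DA,A),E\big)=\mathrm{Hom}(\tau^{-1}N[1],E)=0 .$$
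So the additional generators of $J$ annihilate $N$, and $N$ is a $J$-submodule. Stability forces $N=E$. Hence $E$ is an indecomposable $A$-module and $q(E)\le1$. In particular $|U(E)|\le C\varepsilon$, so $\|U\|_\sigma\le C\varepsilon$.

*Step 4: the widths of $\sigma'$.* Let $\theta$ be good for $\sigma'$. The simples of its heart are stable, so they satisfy $q\le1$. By Cauchy–Schwarz, the symmetrized Euler form of $\mathbb X$ is bounded on them. The antisymmetrized form is the Euler form of $\mathcal D$, which is bounded on them by mutation-finiteness.

Only finitely many Gram matrices therefore occur. The Gram matrix determines $\mathrm{Rad}^\perp$ and the positive definite form $q$ on it. So $\gamma$ has bounded coordinates in the basis of simples, and
$$C\max_i y_i(\theta)\ge|\mathrm{Im}(e^{-i\pi\theta}Z'(\gamma))|\ge\varepsilon\sin\pi\theta-C\eta .$$
Taking $\theta\in[1/4,3/4]$ shows that $\sigma'$ is $\eta$-wide. ∎

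*Proof of Theorem 1.2(i).* Consider the $\sigma$ with $\lambda_1=1$, $\lambda_n<K$ and dense good directions. In cases (a) and (c) they lie in a compact subset of $S/\Gamma$ by Proposition 5.4. In case (b) this applies, after a bounded rescaling, to the deformations given by Proposition 5.5. By (S2) it then holds for the original stability conditions too.

By Corollary 5.3, a dense subset of $\{\kappa<K\}\subset X$ is thus contained in a compact set. So $\kappa$ is proper, and Theorem 1.1 applies, in the form proved above with the set $\mathsf M$. ∎

## 6. The remaining quivers and examples

In this section we prove Theorem 1.2(ii) by showing that the volume $\int_{X_3}(dd^ca)^d$ is infinite. Lemma 2.1 holds without the Mahler property, so this volume is always defined.

**Lemma 6.1.** *If $X_3$ has a moderate compactification, then its volume is finite.*

*Proof.* Multiples of the metrics $a$ and $\alpha_n$ extend as psh metrics to the compactification. The second is strictly psh on an open set, so the extended line bundle is big [Po]. After a modification the compactification is therefore projective. The volume is the mass of a non-pluripolar Monge–Ampère measure on it, which is finite [BEGZ, §1]. ∎

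### 6.1. Mutation-infinite quivers

For a reachable heart, consider the stability conditions for which the numbers $z_i=Z(S_i)$ have absolute value $1$ and pairwise angles less than $\pi/3$. Every non-simple object of the heart has mass greater than $1$. Near this set we therefore have $a=\max_i(-\log|z_i|)$. The Monge–Ampère measure of this function is the Haar measure of the torus $\{|z_i|=1\}/S^1$. Each reachable heart thus contributes the same positive volume.

Such a stability condition determines its heart up to shift, even after rotation. So hearts with non-isomorphic quivers give disjoint subsets of $X_3$. If $Q$ is mutation-infinite, the volume is infinite.

### 6.2. The Kronecker quivers revisited

Let $Q=K_m$ with $m\ge3$, and let $q$ be its Tits form. Order the phases of the two simples so that non-simple stable modules exist. Then all stable classes satisfy $q\le1$, and every primitive class with $q<0$ is stable [Sc]. The same holds throughout the $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$-orbit.

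For every positively oriented basis $\gamma_1,\gamma_2$ of $\Lambda$ with $q(\gamma_i)<0$, this orbit contains the arc
$$Z(\gamma_1)=1,\qquad Z(\gamma_2)=e^{i\vartheta},\qquad \pi/3<\vartheta<2\pi/3 .$$
Along it the shortest classes are exactly $\pm\gamma_1$ and $\pm\gamma_2$. So all these arcs carry the same positive mass.

An autoequivalence identifying points of two arcs preserves the set of stable classes. It then preserves their limiting cone $\{q\le0\}$, and hence $q$. The values $q(\gamma_1)$ are unbounded, so infinitely many of the arcs have disjoint images. The volume is again infinite. Together with Lemma 6.1 and Section 6.1, this completes the *proof of Theorem 1.2(ii)*. ∎

For $m=2$ the cone $\{q\le0\}$ is a line and these arcs disappear. The quiver comes from an annulus and belongs to case (a). The horizontal degeneration of [BMS, §1.2], where the imaginary root becomes short, is an end with $\kappa\to\infty$. By Theorem 1.1 it is a puncture of an algebraic curve.
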